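\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\K{{\mathcal K}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Fourier frames for Cantor measures with real base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A80, 42C15, 11R06}
\keywords{Fourier frames, Cantor measure, Bernoulli convolution}

\begin{abstract}
Let $b>1$ be a real number that is not an algebraic unit. We prove that the Cantor measure with base $b$ admits a Fourier frame if and only if $b\ge2$ and no power of $b$ is an odd integer. Thus, for all but countably many $b>2$, this measure has a Fourier frame although it is not spectral. We also find new obstructions for units, which complete the classification for algebraic bases of degree at most two.
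\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{}
Write $e_\lambda(x)=e^{2\pi i\lambda x}$. A probability measure $\mu$ on $\R$ \emph{admits a Fourier frame} if there are a countable set $\Lambda\subset\R$ and constants $0<A\le B<\infty$ with
$$
A\|f\|^2\le\sum_{\lambda\in\Lambda}|\langle f,e_\lambda\rangle|^2\le B\|f\|^2,\qquad f\in L^2(\mu).
$$
It is \emph{spectral} if the $e_\lambda$ can be chosen to form an orthonormal basis. For real $b>1$, let $\mu_b$ be the distribution of $\sum_{j\ge1}\omega_jb^{-j}$, where the digits $\omega_j$ are independent and uniform in $\{0,1\}$. This is a Cantor measure for $b>2$, Lebesgue measure on $[0,1]$ for $b=2$, and an overlapping Bernoulli convolution for $b<2$. Using the digits $\{0,2\}$ instead only dilates the measure.

\subsection{}
Jorgensen and Pedersen \cite{JP} showed that $\mu_b$ is spectral for even integers $b$, and Dai \cite{Dai} showed that no other real base gives a spectral measure. Strichartz \cite{Str} asked whether $\mu_3$ has a Fourier frame. De Dios Pont, Liehr and Taylor \cite{DLT} proved that no odd integer base has one. Independently, Fu, Song and Wang \cite{FSW} excluded every $b>2$ having an odd integer among its powers. This obstruction was extended to more digits by Fu and Wang \cite{FW} and by Wang and Tang \cite{WT}. The latter authors also proved that $\mu_b$ has no Fourier frame for $1<b<2$ \cite[Theorem~1.2]{WT}; see \cite{Wang} for higher dimensions.

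All of these results on frames are negative. As far as we know, the even integers were the only bases known to carry a Fourier frame, and every other base $b>2$ not covered by \cite{FSW} was undecided. Lai and Wang \cite{LW} did construct non-spectral singular measures with Fourier frames, but their digit sets change from one scale to the next.

\subsection{}
Our main result shows that the known obstructions are the only ones, unless $b$ is an algebraic unit, that is, an algebraic integer of norm $\pm1$.

\begin{theorem}\label{thm:main}
Let $b>1$ be a real number that is not an algebraic unit. Then $\mu_b$ admits a Fourier frame if and only if $b\ge2$ and $b^m$ is not an odd integer for any $m\ge1$.
\end{theorem}

The new part is the existence of frames. It applies to every transcendental $b>2$, to every non-integer rational $b>2$, and to bases such as $\sqrt6$ and $2+\sqrt7$. None of these measures is spectral. Since $\widehat{\mu_b}$ has power decay for almost every $b$ by the Erd\H{o}s--Kahane argument \cite{PSS}, we also obtain singular self-similar measures with both power Fourier decay and a Fourier frame.

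The hypothesis on $b$ cannot be dropped, and both answers occur among units.

\begin{theorem}\label{thm:units}
Let $b>2$ be an algebraic unit.
\begin{enumerate}
\item If some power of $b$ is quadratic, then $\mu_b$ has no Fourier frame.
\item If $b$ is cubic with non-real conjugates and $b<2\sqrt2$, then $\mu_b$ has no Fourier frame.
\item If $b>3$ and $b$ has a conjugate of modulus at least $3b$, then $\mu_b$ has a Fourier frame.
\end{enumerate}
\end{theorem}

Examples are, respectively, $1+\sqrt2$, the real root of $x^3-2x^2-1$, and the root of $x(x-4)(x+20)+1$ in $(3,4)$. The two theorems settle every base except certain units of degree at least three. We do not have a full classification of those.

\subsection{}
We first construct weighted frames, in the sense of \cite{DHW}, and then remove the weights by the theorem of Freeman and Speegle \cite{FS}. The passage through weights goes back to \cite{NOU}. The weighted frames come from positive definite functions on the discrete group $\Z[b,b^{-1}]$, through a Hahn--Banach argument, so they are not explicit. For algebraic integers we borrow Garsia's separation argument \cite{Gar}, as well as ideas from spectral gap estimates for spin chains and kinetically constrained models \cite{Nac,AD,MT}. Theorem~\ref{thm:units}(1) and (2) start from the dominated convergence argument of \cite{DLT,FSW}.

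\section{Preliminaries}

\subsection{}
From now on $b>2$ and $D=1/(b-1)<1$. Let $\nu$ be the fair Bernoulli measure on $\Omega=\{0,1\}^\N$. For a bounded integer sequence $\eta$ put $a(\eta)=\sum_{j\ge1}\eta_jb^{-j}$; finite words are padded with zeros. Distinct words of length $m$ satisfy
\begin{equation}\label{eq:sep}
|a(\omega)-a(\omega')|\ge b^{-m}.
\end{equation}
The map $a$ is a homeomorphism of $\Omega$ onto a Cantor set $C_b\subset[0,D]$, whose largest gap has length $(1-D)/b$. We identify $H=L^2(\mu_b)$ with $L^2(\nu)$.

Let $V_n\subset H$ consist of the functions of the first $n$ digits. Let $X_j$ be the operator that flips the $j$th digit, and put
$$
E_j=\tfrac12(I+X_j),\qquad Q_j=I-E_j,\qquad E_K=\prod_{j\in K}E_j .
$$
The Walsh functions $w_F=\prod_{j\in F}(-1)^{\omega_j}$, with $F\subset\N$ finite, form an orthonormal basis of $H$. We have $Q_jw_F=w_F$ if $j\in F$, and $Q_jw_F=0$ otherwise.

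\subsection{}
Let $\Gamma=\Z[b,b^{-1}]$, regarded as a discrete additive group, and let $\widehat\Gamma$ be its compact dual. Let $\Delta$ be the set of finitely supported sequences with entries in $\{0,\pm1\}$, and $\Delta_J$ the set of those supported in $J$. For $\delta\in\Delta$ define $U^\delta f(\omega)=f(\omega-\delta)$ if $\omega-\delta\in\Omega$, and $U^\delta f(\omega)=0$ otherwise. For $\gamma\in\Gamma$ put
$$
U_\gamma=\sum_{\delta\in\Delta:\ a(\delta)=\gamma}U^\delta .
$$
Since $a$ is injective on $\Omega$, the summands have orthogonal initial spaces and orthogonal ranges. The sum therefore converges strongly to a partial isometry.

We call $\varphi:\Gamma\to\C$ \emph{admissible} if it is positive definite and $\varphi(\gamma)U_\gamma\ne0$ for only finitely many $\gamma$. In that case we set
$$
S_\varphi=\sum_{\gamma\in\Gamma}\varphi(\gamma)U_\gamma=\sum_{\delta\in\Delta}\varphi(a(\delta))U^\delta .
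$$
A finitely supported $\psi$ is positive definite exactly when $\widehat\psi(\chi)=\sum_\gamma\psi(\gamma)\overline{\chi(\gamma)}\ge0$ on $\widehat\Gamma$. Positive definiteness is preserved by convolution with such a $\psi$, by pointwise products, and by extension by zero from a subgroup.

\subsection{}
We need two arithmetic facts.

\begin{lemma}\label{lem:arith}
Let $b>2$ be an algebraic integer.
\begin{enumerate}
\item In a non-trivial finite relation $\sum_{j\in\Z}\eta_jb^{-j}=0$ with integer coefficients, the non-zero coefficient of largest index is divisible by the norm of $b$.
\item Suppose that no power of $b$ is an integer. Then the conjugates of $b$ do not all have the same modulus. Moreover, there is $L\ge1$ such that every polynomial $p$ with coefficients in $\{0,\pm1\}$ and $p(b)\in\Z$ has degree at most $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficient in (1) is the constant term of a multiple in $\Z[x]$ of the minimal polynomial. If all $d$ conjugates had modulus $b$, then $b^d$ would be an integer. So in (2) we may take a conjugate $b'$ of largest modulus and a conjugate $b''$ of smaller modulus. If $p$ has degree $t$, then
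$$
(1-D)|b'|^t\le|p(b')|=|p(b'')|\le(t+1)\max(1,|b''|)^t,
$$
which bounds $t$.
\end{proof}

\section{Translations on Cantor sets}

Let $P_\lambda$ be the orthogonal projection onto $\C e_\lambda$ in $H$, and let $\mathcal C$ be the cone of finite non-negative combinations of the $P_\lambda$. Let $\K$ be the weak-$*$ closure of $\mathcal C$ in $B(H)$, the dual of the trace class. It is a convex cone of positive operators, closed under bounded limits in the weak operator topology. We show that $\K$ contains every $S_\varphi$, and then explain how $\K$ produces frames.

\begin{lemma}\label{lem:limit}
Fix $\gamma\in\Gamma$. For words $\omega,\omega'$ of length $m$ put $t(\omega,\omega')=b^m(a(\omega)-a(\omega')-\gamma)$. Let $\kappa:\Gamma\to\C$ be bounded, with $\kappa(t)=0$ for $|t|\ge1$. Then, for $f,g\in V_n$,
$$
\lim_{m\to\infty}2^{-m}\sum_{\omega,\omega'\in\{0,1\}^m}\kappa(t(\omega,\omega'))f(\omega')\overline{g(\omega)}=\kappa(0)\langle U_\gamma f,g\rangle .
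$$
\end{lemma}

\begin{proof}
The terms with $t=0$ give $\kappa(0)\sum\langle U^\delta f,g\rangle$, summed over $\delta\in\Delta_{[1,m]}$ with $a(\delta)=\gamma$. This tends to the right-hand side. For fixed $\omega$, the numbers $t(\omega,\omega')$ are $1$-separated by \eqref{eq:sep}, so at most two of them contribute. It therefore suffices to prove $\nu(B_m)\to0$, where $B_m$ is the set of $\omega\in\Omega$ such that $0<|t(\omega|m,\omega')|<1$ for some word $\omega'$.

A point lying in infinitely many $B_m$ belongs to $G=\{\omega:a(\omega)\in C_b+\gamma\}$. By martingale convergence, for almost every $\omega\in G$ the conditional probability of $G$ given $\omega|m$ tends to $1$. Fix such an $\omega$, write $a(\omega)-\gamma=a(\omega')$ with $\omega'\in\Omega$, and put $t_m=t(\omega|m,\omega'|m)\in[-D,D]$.

Rescale the cylinder of $\omega|m$ onto $C_b$. Then $C_b+\gamma$ becomes a union of translates $C_b-t$, where $t$ runs over a $1$-separated set containing $t_m$. This union misses the interval $(D-t_m,1-t_m)$. For $0<t\le D$, the interval $(D-t,1-t)$ meets $C_b$: either it contains $D$, or it lies in $[0,D]$ and is longer than every gap. Its $\mu_b$-measure is thus positive and continuous in $t$, and so is bounded below on $[c,D]$ for each $c>0$. By the choice of $\omega$, we get $\limsup t_m\le0$. The symmetry $x\mapsto D-x$ gives $\liminf t_m\ge0$.

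Thus $t_m\to0$. Since $t_{m+1}-bt_m$ is an integer, eventually $t_{m+1}=bt_m$, which forces $t_m=0$. By separation, $\omega\notin B_m$ for large $m$. Hence $\nu(\limsup B_m)=0$.
\end{proof}

\begin{proposition}\label{prop:cone}
If $\varphi$ is admissible, then $S_\varphi\in\K$. Moreover, $S_\varphi$ is a norm limit of operators $S_\psi$, where $\psi$ is positive definite and has finite support contained in that of $\varphi$.
\end{proposition}

\begin{proof}
For the second assertion take $\psi_i(\gamma)=\varphi(\gamma)\,|\Phi_i\cap(\Phi_i+\gamma)|/|\Phi_i|$, where $(\Phi_i)$ is a F\o lner sequence in $\Gamma$. It remains to treat a finitely supported $\psi$.

Put $\tau(\lambda)=\sum_\gamma\psi(\gamma)e^{-2\pi i\lambda\gamma}\ge0$ and $\rho(x)=\max(0,1-|x|/(1-D))$. Write $\rho(x)=\int e^{2\pi i\lambda x}\phi(\lambda)\,d\lambda$, where $\phi$ is a probability density. The operator
$$
Z_m=2^m\int_\R\tau(b^m\lambda)P_{b^m\lambda}\,\phi(\lambda)\,d\lambda
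$$
lies in $\K$ and has kernel $2^m\sum_\gamma\psi(\gamma)\rho(b^m(x-y-\gamma))$. An interval of length $2(1-D)b^{-m}$ meets at most two cylinders of level $m$. Schur's test therefore gives $\|Z_m\|\le2\sum|\psi(\gamma)|$.

Split both variables into cylinders of level $m$ and apply Lemma~\ref{lem:limit} with
$$
\kappa(t)=\iint\rho(t+x-y)\,d\mu_b(x)\,d\mu_b(y).
$$
This shows that $Z_m\to\kappa(0)S_\psi$ in the weak operator topology. Since $\kappa(0)>0$, we get $S_\psi\in\K$.
\end{proof}

We use the following case of the Freeman--Speegle theorem \cite{FS}. If $(u_i)$ are unit vectors, $c_i>0$, and $\sum c_i\langle\cdot,u_i\rangle u_i$ is bounded and invertible, then some sequence drawn from the $u_i$, with repetitions allowed, is a frame. The multiplicities are at most the upper frame bound, so the repetitions may be deleted.

\begin{proposition}\label{prop:criterion}
Suppose that there are $0<A\le B$ with the following property. For all $n$ and $\varepsilon>0$ there are $R\in\K$ and $n'$ such that $\|R\|\le B$ and
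$$
\langle Rf,f\rangle\le\varepsilon\|f\|^2\quad(f\in V_n),\qquad
\langle Rf,f\rangle\ge A\|f\|^2\quad(f\perp V_{n'}).
$$
Then $\mu_b$ admits a Fourier frame.
\end{proposition}

\begin{proof}
We first replace $R$ by an element of $\mathcal C$ of controlled norm. Fix $m$ and $\varepsilon'>0$. Let $\mathcal C'$ be the set of $S\in\mathcal C$ whose compression to $V_m$ is at distance less than $\varepsilon'$ from that of $R$. This set is convex and has $R$ in its weak-$*$ closure. We claim that it contains an $S$ with $\|S\|<2B$. Otherwise, Hahn--Banach in the space of compact self-adjoint operators gives a self-adjoint $\Theta$ of trace norm $1$ with $\tr(\Theta S)\ge2B$ on $\mathcal C'$. Then $\tr(\Theta R)\ge2B$, contradicting $\|R\|\le B$.

Fix an integer $M$ with $AM\ge24B+4$, and put $\varepsilon_j=2^{-j-1}$. We choose $n_1<n_2<\cdots$ and $S_j\in\mathcal C$ with $\|S_j\|\le2B$ such that
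\begin{align*}
\langle S_jf,f\rangle&\le\varepsilon_j^2\|f\|^2&&\text{if }f\in V_{n_j}\text{ or }f\perp V_{n_{j+M+2}},\\
\langle S_jf,f\rangle&\ge\tfrac A2\|f\|^2&&\text{if }f\in V_{n_{j+M+1}}\ominus V_{n_{j+1}}.
\end{align*}
Given $n_i$, take $R_i$ from the hypothesis with $n=n_i$ and $\varepsilon=\varepsilon_i^2/2$. If $j=i-M-1\ge1$, use the claim to choose $S_j$ approximating $R_j$ on $V_{n_i}$. Then take $n_{i+1}$ beyond the index $n'$ of $R_i$, and so large that the finite rank operator $S_j$ is as small as required on $V_{n_{i+1}}^\perp$.

Let $f_i$ be the component of $f\in H$ in $V_{n_{i+1}}\ominus V_{n_i}$. Put $g_j=f_{j+1}+\dots+f_{j+M}$ and $h_j=f_j+f_{j+M+1}$. Then $\|S_j^{1/2}(f-g_j-h_j)\|\le2\varepsilon_j\|f\|$, and hence
\begin{align*}
\langle S_jf,f\rangle&\le4B\|g_j+h_j\|^2+8\varepsilon_j^2\|f\|^2,\\
\tfrac A2\|g_j\|^2&\le3\langle S_jf,f\rangle+6B\|h_j\|^2+12\varepsilon_j^2\|f\|^2 .
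\end{align*}
Summing the first inequality shows that $S=\sum_jS_j$ is bounded. Summing the second gives, for $f\perp V_{n_{M+1}}$,
$$
\tfrac{AM}2\|f\|^2\le3\langle Sf,f\rangle+(12B+1)\|f\|^2 .
$$
So $\langle Sf,f\rangle\ge\frac13\|f\|^2$ on a subspace of finite codimension, and $S$ is a positive Fredholm operator. The exponentials are complete in $H$, so adding finitely many $P_\lambda$ makes $S$ injective, hence invertible. The Freeman--Speegle theorem finishes the proof.
\end{proof}

\section{The construction argument}

For $k\ge1$ define a positive definite function on $\Gamma$ by $\varphi_k(cb^{-k})=(-1)^c$ for $c\in\Z$, and $\varphi_k=0$ elsewhere.

For finite $J$, call $Y=\sum_{\eta\in\Delta_J}y(\eta)U^\eta$ \emph{tame on $J$} if $\sum_\eta y(\eta)z^\eta\ge0$ whenever all $|z_j|=1$. Products of operators that are tame on disjoint sets are tame, and so are non-negative combinations of tame operators. If $Y$ is tame, then $\psi_Y=\sum_\eta y(\eta)\one_{\{a(\eta)\}}$ is positive definite. So is $\varphi_k*\psi_Y$, and
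\begin{equation}\label{eq:conv}
(\varphi_k*\psi_Y)(a(\delta))=\sum_\eta y(\eta)\,\varphi_k(a(\delta-\eta)).
\end{equation}

\subsection{Bases without small relations}

\begin{proposition}\label{prop:free}
The measure $\mu_b$ admits a Fourier frame if $b>2$ is not an algebraic integer. The same holds if $b>3$ has a conjugate $b'$ with $|b'|\ge3b$.
\end{proposition}

\begin{proof}
We claim that there is no non-trivial finite integer relation
\begin{equation}\label{eq:relation}
\sum_{j\in\Z}\eta_jb^{-j}=0,\qquad|\eta_j|\le1\ \ (j<0),\qquad|\eta_j|\le2\ \ (j>0).
\end{equation}
Suppose first that $b$ is not an algebraic integer, and let $\eta_i$ be the first non-zero coefficient. It cannot be $\pm1$. Hence $i\ge0$ and $2\le|\eta_i|\le2\sum_{l\ge1}b^{-l}=2D<2$, a contradiction.

In the second case let $x^t$ be the highest power in $p(x)=\sum_{j\ne0}\eta_jx^{-j}$, and note that $p(b)=p(b')=-\eta_0$. If $t<0$, then $0<|p(b)|<1$. If $t>0$, then $|p(b)|<2b^t<\frac34|b'|^t\le|p(b')|$. Both are impossible, which proves the claim.

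Let $Y$ be tame on $(k,m]$. By the claim, a term of \eqref{eq:conv} is non-zero only if $\delta-\eta$ is supported on $\{k\}$. So $\varphi_k*\psi_Y$ is admissible, with operator $(I-X_k)Y$. Proposition~\ref{prop:cone} gives $Q_kY\in\K$.

The operator $I-\frac23Q_j=\frac23I+\frac13X_j$ is tame on $\{j\}$, since $\frac23+\frac13(z+\bar z)\ge0$. Therefore
$$
I-\prod_{n<j\le m}\bigl(I-\tfrac23Q_j\bigr)=\sum_{n<k\le m}\tfrac23Q_k\prod_{k<j\le m}\bigl(I-\tfrac23Q_j\bigr)\in\K .
$$
As $m\to\infty$ we obtain $R\in\K$ with $Rw_F=(1-3^{-|F\cap(n,\infty)|})w_F$. This operator vanishes on $V_n$ and lies between $\frac23$ and $1$ on $V_n^\perp$. Apply Proposition~\ref{prop:criterion}.
\end{proof}

\subsection{Algebraic integers of even norm}

\begin{proposition}\label{prop:even}
If $b>2$ is an algebraic integer of even norm, then $\mu_b$ admits a Fourier frame.
\end{proposition}

\begin{proof}
\emph{Step 1: a subcone of $\K$.}
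For $\chi\in\widehat\Gamma$ and $k\ge0$, let
$$
P^k_\chi=2^{-k}\sum_{\delta\in\Delta_{[1,k]}}\chi(a(\delta))U^\delta .
$$
This is the projection onto the functions $\chi(a(\omega|k))\,g(\omega_{k+1},\omega_{k+2},\dots)$. Put $\Gamma_k=b^{-k}\Z[b]$. By Lemma~\ref{lem:arith}(1), $a(\delta)\in\Gamma_k$ if and only if $\delta\in\Delta_{[1,k]}$. Hence $P_\chi^k=S_\varphi$ with $\varphi=2^{-k}\chi\one_{\Gamma_k}$. The cone $\mathcal T$ of finite non-negative combinations of these projections is thus contained in $\K$.

Because the norm is even, $b^{-k}p(b)\mapsto(-1)^{p(0)}$, for $p\in\Z[x]$, is a well-defined character of $\Gamma_k$. Extend it to $\chi_k\in\widehat\Gamma$. Then $P_\chi^{k-1}-P_\chi^k=P^k_{\chi\chi_k}$. Consequently $P^m_\chi-P^{m'}_\chi\in\mathcal T$ for $m\le m'$. Weighted averages of these differences over $\chi$ also lie in $\mathcal T$, since each set $\{P^j_\chi:\chi\in\widehat\Gamma\}$ is compact and spans a finite-dimensional space.

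\emph{Step 2: random characters.}
No conjugate of $b$ has modulus $1$, since otherwise the set of conjugates would be closed under inversion and $b$ would be a unit. Let $\iota:\Q(b)\to W$ be the product of the embeddings $\sigma$ with $|\sigma b|>1$, one from each complex conjugate pair. We put the identity embedding first and give $W$ the maximum norm. The norm of a non-zero algebraic integer has modulus at least $1$. So there is $r\in(0,1-D)$ such that $|\iota t|>r$ for all non-zero $t\in\Z[b]$ satisfying
\begin{equation}\label{eq:small}
|\sigma t|\le1+(1-|\sigma b|)^{-1}\qquad\text{whenever }|\sigma b|<1 .
\end{equation}
Choose a continuous positive definite $\rho\ge0$ on $W$ with $\rho(0)=1$, supported in the ball of radius $r$. Let $\xi$ be a random real linear functional on $W$ with $\E e^{2\pi i\xi(v)}=\rho(v)$. For given $m$, consider the random character
$$
\chi(\gamma)=\exp\bigl(2\pi i\,\xi(\iota(b^m\gamma))\bigr).
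$$
The series $a_W(\omega)=\sum\omega_j\iota(b^{-j})$ converges uniformly. So, as $m'\to\infty$, the projections $P_\chi^{m'}$ decrease to the rank one projection $P^\infty_\chi$ onto $\exp(2\pi i\,\xi(\iota(b^m)a_W))$.

Let $\psi$ be positive definite with finite support in some $\Gamma_k$. For large $m$, every number $t=b^m(a(\delta)-\gamma)$ with $\delta\in\Delta_{[1,m]}$ and $\psi(\gamma)\ne0$ lies in $\Z[b]$ and satisfies \eqref{eq:small}. Thus $\rho(\iota t)=0$ unless $t=0$, and we get the exact identity
\begin{equation}\label{eq:exact}
2^m\,\E\bigl[\widehat\psi(\chi)P^m_\chi\bigr]=S_\psi .
\end{equation}
The operator $Z_m=2^m\E[\widehat\psi(\chi)P^\infty_\chi]$ is positive and of trace class. Its kernel is
$$
2^m\sum_\gamma\psi(\gamma)\,\rho\bigl(\iota(b^m)(a_W(\omega)-a_W(\omega')-\iota\gamma)\bigr).
$$
The function $\kappa(t)=\iint\rho(\iota t+a_W(\omega)-a_W(\omega'))\,d\nu\,d\nu$ vanishes for $|t|\ge1$, as one sees from the first coordinate. Fix $n$, and write $\tr_n$ for the trace of the compression to $V_n$. Lemma~\ref{lem:limit} gives
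\begin{equation}\label{eq:gain}
\tr_nZ_m\to\kappa_0\tr_nS_\psi ,
\end{equation}
where $\kappa_0=\kappa(0)\in(0,1]$ does not depend on $\psi$ or $n$.

\emph{Step 3: iteration.}
Given $T\in\mathcal T$ and $\varepsilon>0$, we claim that there are $T'\in\mathcal T$, $R'\in\K$ and a compact $Z\ge0$ with
\begin{gather*}
\|T-T'-R'-Z\|\le\varepsilon,\qquad\tr_nR'\le\varepsilon,\\
\tr_nT'\le(1-\kappa_0)\tr_nT+\varepsilon .
\end{gather*}
Indeed, by Proposition~\ref{prop:cone} we can approximate $T$ in norm by some $S_\psi$ as in Step~2. For large $m$, use \eqref{eq:exact} to write $S_\psi=T'+R'+Z_m$, where
$$
T'=2^m\E\bigl[\widehat\psi(\chi)(P^m_\chi-P^{m'}_\chi)\bigr],\qquad
R'=2^m\E\bigl[\widehat\psi(\chi)(P^{m'}_\chi-P^\infty_\chi)\bigr].
$$
By Step~1, $T'\in\mathcal T$, and $R'$ is a bounded strong limit of elements of $\mathcal T$. The bound on $\tr_nT'$ follows from \eqref{eq:gain}. Finally, $\tr_nR'\to0$ as $m'\to\infty$ by dominated convergence. This proves the claim.

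Start from $T=I$ and apply the claim $N$ times, with $\varepsilon/N$ in place of $\varepsilon$. Let $R\in\K$ be the sum of the last $T'$ and all the $R'$, and let $Z$ be the sum of the compact terms. Then
$$
\|I-R-Z\|\le\varepsilon,\qquad\tr_nR\le(1-\kappa_0)^N2^n+2\varepsilon .
$$
So $\|R\|\le1+\varepsilon$, and compactness of $Z$ gives $\langle Rf,f\rangle\ge(1-2\varepsilon)\|f\|^2$ on $V_{n'}^\perp$ for large $n'$. Taking $N$ large and $\varepsilon$ small, Proposition~\ref{prop:criterion} applies with $A=\frac12$ and $B=2$.
\end{proof}

\subsection{Algebraic integers of odd norm}
In this subsection $b>2$ is an algebraic integer whose norm has modulus at least $3$, and no power of $b$ is an integer.

By Lemma~\ref{lem:arith}, if $\delta\in\Delta$ and $a(\delta)\in\Z b^{-k}$, then $\delta$ is supported in $[k-L,k]$. Hence $\varphi_k$ is admissible. For $k>L$, the operators $G_k=S_{\varphi_k}\ge0$ are shifts of a single operator, and $G_k$ acts on the digits in $[k-L,k]$. Lemma~\ref{lem:arith}(1) also shows that the last non-zero coefficient of a relation cannot be $\pm1$ or $\pm2$. Therefore $S_{\psi_Y}=Y$ for every tame $Y$. Likewise, if $Y$ is tame on a subset of $(k,\infty)$, the non-zero terms of \eqref{eq:conv} have $\delta=\eta$ beyond $k$. Proposition~\ref{prop:cone} now gives
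\begin{equation}\label{eq:GY}
Y\in\K\quad\text{and}\quad G_kY\in\K\qquad\text{for $Y$ tame on a subset of }(k,\infty).
\end{equation}

The \emph{$k$-line} through $\omega$ is the set of $\omega'\in\Omega$ with $\omega-\omega'\in\Delta$ and $a(\omega-\omega')\in\Z b^{-k}$. The value $G_kf(\omega)$ is a signed sum of $f$ over this line. Flipping the $k$th digit preserves the line and reverses the sign, so $G_kE_k=0$. Call the flip at $k$ \emph{legal} for $\omega$ if the line contains only $\omega$ and its flip. Legality depends only on the digits in $[k-L,k)$. If $G_kf=0$, then $f$ is invariant under legal flips at $k$.

\begin{lemma}\label{lem:word}
There is a word $u$ such that any two words of the same length beginning with $u$ are connected by legal flips at positions greater than $L$.
\end{lemma}

\begin{proof}
Let $v_j$ be the image of $b^{-j}$ in the Minkowski space $\mathcal V=\Q(b)\otimes_\Q\R$. No power of $b$ is rational, so the hyperplanes $\mathcal H_j=\{\ell\in\mathcal V^*:\ell(v_j)=0\}$ are distinct.

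Let $\mathcal V_0$ be the sum of the factors of $\mathcal V$ on which the modulus of $b$ is least. It is a proper subspace by Lemma~\ref{lem:arith}(2), and it contains no $v_j$. Choose $\ell_0$ vanishing on $\mathcal V_0$ but at no $v_j$. Since $v_j/|v_j|$ approaches $\mathcal V_0$, the distance from $\ell_0$ to $\mathcal H_j$ tends to zero. Take an open ball $\mathcal O$ around $\ell_0$ that misses $\mathcal H_1,\dots,\mathcal H_L$. Then choose $k_0\ge L$ such that $\mathcal H_k$ meets $\mathcal O$ for all $k>k_0$.

Define $\omega(\ell)\in\Omega$ by $\omega(\ell)_j=1$ if and only if $\ell(v_j)>0$, and put $u=\omega(\ell_0)|k_0$. Suppose that $\ell$ lies on $\mathcal H_j$, with $j>L$, but on no $\mathcal H_i$ with $i<j$. Then the flip at $j$ is legal for $\omega=\omega(\ell)$. Indeed, every $\omega'$ on the $j$-line satisfies $\sum_{i<j}(\omega_i-\omega_i')\ell(v_i)=0$. All terms are non-negative, so $\omega_i'=\omega_i$ for $i<j$.

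Fix $k>k_0$ and a generic $\ell_1\in\mathcal H_k\cap\mathcal O$. It lies on no $\mathcal H_j$ with $j<k$, and the segment from $\ell_0$ to $\ell_1$ crosses these hyperplanes one at a time. Following the segment, we connect $\omega(\ell_0)|(k-1)$ to $\omega(\ell_1)|(k-1)$ by legal flips. There we may flip the $k$th digit and then retrace our steps. So the two extensions of $\omega(\ell_0)|(k-1)$ by one digit are connected. By induction on $k$, every word of length $k$ beginning with $u$ is connected to $\omega(\ell_0)|k$.
\end{proof}

\begin{proposition}\label{prop:odd}
Under the assumptions of this subsection, $\mu_b$ admits a Fourier frame.
\end{proposition}

\begin{proof}
\emph{Step 1: two operators vanishing on $V_n$.}
Choose $M>L$ such that a random word of length $M$ avoids $u$ with probability at most $\frac1{16}$. Fix $n$, and for $i\ge1$ put
$$
K_i=(n+(i-1)M,\,n+iM],\qquad h_i=\sum_{k:\ [k-L,k]\subset K_i\cup K_{i+1}}G_k .
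$$
Write $A_i=E_{K_i}$, and let $\Pi_i$ be the projection onto $\ker h_i$. Then $\Pi_i\ge A_iA_{i+1}$.

All the $h_i$ are shifts of one operator. So there is $\theta>0$, independent of $i$ and $n$, such that $0\le\theta h_i\le I$ and $I-\theta h_i$ is tame on $K_i\cup K_{i+1}$. Let $c$ be the least positive eigenvalue of $\theta h_i$. For $p\in\{0,1\}$, with congruences taken modulo $2$, put
$$
R_p=I-\prod_{i\equiv p}(I-\theta h_i).
$$
The factors act on disjoint sets of digits. Each finite truncation of $R_p$ equals $\sum_i\theta h_i\prod_{i'>i}(I-\theta h_{i'})$, so $R_p\in\K$ by \eqref{eq:GY}. Also $R_p$ vanishes on $V_n$, and
\begin{equation}\label{eq:Rp}
c\Bigl(I-\prod_{i\equiv p}\Pi_i\Bigr)\le R_p\le I .
\end{equation}

\emph{Step 2: a lower bound.}
Let $\mathcal U$ be the event that $u$ does not occur in $K_i$. By Lemma~\ref{lem:word}, outside $\mathcal U$ a function in $\ker h_i$ does not depend on the digits in $K_{i+1}$. Hence
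$$
\|A_i(I-A_{i+1})\Pi_i\|\le\|A_i\one_{\mathcal U}\|\le\tfrac14 .
$$
The operator $A_i(I-A_{i+1})\Pi_i$ also vanishes on the range of $A_iA_{i+1}$. So for every $g\in H$,
\begin{equation}\label{eq:local}
\|A_i(I-A_{i+1})g\|^2\le2\|(I-\Pi_i)g\|^2+\tfrac18\|(I-A_iA_{i+1})g\|^2 .
\end{equation}

Let $1\le s\le N$ and $f\perp V_{n+NM}$. For $i\ge s$ put $g_i=A_s\cdots A_{i-1}f$, so that $g_s=f$, and put $d_i=g_i-g_{i+1}$. The $d_i$ are orthogonal, and $g_i\to0$. Taking $g=g_i$ in \eqref{eq:local} gives
$$
\|d_{i+1}\|^2\le2\|(I-\Pi_i)g_i\|^2+\tfrac18\bigl(\|d_i\|^2+\|d_{i+1}\|^2\bigr).
$$
The projection $A_s\cdots A_{i-1}$ commutes with $\Pi_i$. It is dominated by the product of the $\Pi_{i'}$ with $s\le i'<i$ and $i'\equiv i$. Therefore
$$
\|(I-\Pi_i)g_i\|\le\Bigl\|(I-\Pi_i)\prod_{s\le i'<i,\ i'\equiv i}\Pi_{i'}f\Bigr\| .
$$
The squares of the right-hand sides telescope in each parity class. Summing over $i\ge s$ and using \eqref{eq:Rp}, we obtain
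\begin{equation}\label{eq:As}
\|A_sf\|^2=\sum_{i>s}\|d_i\|^2\le\tfrac2c\langle(R_0+R_1)f,f\rangle+\tfrac14\|f\|^2 .
\end{equation}

\emph{Step 3: Walsh functions of high degree.}
Let $J=(n,n+NM]$ and define
$$
\Sigma=2^{-NM}\sum_{\zeta}\prod_{j\in J}\bigl(I+\tfrac12\zeta_jX_j\bigr),
$$
where the sum is over $\zeta\in\{\pm1\}^J$ with $\sum\zeta_j\le NM/2-N/4$. This operator is tame, so it lies in $\K$. Its eigenvalue on $w_F$ is the probability that $\sum\zeta_j\le NM/2-N/4$, for independent signs with mean $-\frac12$ on $F$ and $\frac12$ off $F$. By Chebyshev's inequality, this is at most $16M/N$ if $F\cap J=\varnothing$, and at least $1-16M/N$ if $|F\cap J|\ge N/2$. Choose $N$ with $16M/N\le\min(\varepsilon,\frac12)$.

If $|F\cap J|<N/2$, then $A_sw_F=w_F$ for at least half of the indices $s\le N$. Hence $\Sigma+\frac1N\sum_{s\le N}A_s\ge\frac12I$. Put $R=\frac2c(R_0+R_1)+\Sigma\in\K$. Averaging \eqref{eq:As} over $s$ gives $\langle Rf,f\rangle\ge\frac14\|f\|^2$ for $f\perp V_{n+NM}$. Moreover $\|R\|\le1+4/c$, and $R\le\varepsilon$ on $V_n$. Since $c$ does not depend on $n$ or $\varepsilon$, Proposition~\ref{prop:criterion} applies.
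\end{proof}

\section{The contradiction argument}

Let $J\subset\N$ be finite. For $\chi\in\widehat\Gamma$ define $e_\chi\in L^2(\{0,1\}^J)$ by $e_\chi(\omega)=\chi(a(\omega))$. Put $\mathcal Z_k=\{\chi:\chi(b^{-k})=-1\}$.

\begin{lemma}\label{lem:obstruction}
Suppose that $\mu_b$ has a Fourier frame with bounds $A,B$. Then there is a finite measure $\sigma$ on $\widehat\Gamma$, supported on $\{1\}\cup\bigcup_{k\in J}\mathcal Z_k$, such that
\begin{equation}\label{eq:sigma}
A\|f\|^2\le\int|\langle f,e_\chi\rangle|^2\,d\sigma\le B\|f\|^2,\qquad f\in L^2(\{0,1\}^J).
\end{equation}
Moreover, let $\varnothing\ne F\subset J$. For $k\in F$, let $\Pi_k$ be an orthogonal projection fixing $e_\chi$ for all $\chi\in\mathcal Z_k$. Then
\begin{equation}\label{eq:test}
A\le B\sum_{k\in F}\|\Pi_kw_F\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of frequencies. Put $\chi_{\lambda,n}(\gamma)=e^{2\pi i\lambda b^{-n}\gamma}$, and let $\sigma_n$ be the sum over $\lambda\in\Lambda$ of point masses at $\chi_{\lambda,n}$ with weights
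$$
\prod_{j\in\N\setminus(J+n)}\cos^2(\pi b^{-j}\lambda).
$$
The frame inequalities for functions of the digits in $J+n$ say that $\sigma_n$ satisfies \eqref{eq:sigma}. Summing over an orthonormal basis bounds its mass by $2^{|J|}B$. Let $\sigma$ be a weak-$*$ limit point of $(\sigma_n)$. It too satisfies \eqref{eq:sigma}.

The measure $|\langle1,e_\chi\rangle|^2\,d\sigma_n$ is the sum of point masses at $\chi_{\lambda,n}$ with the summable weights $|\widehat{\mu_b}(\lambda)|^2$. For each $\lambda$ we have $\chi_{\lambda,n}\to1$. By dominated convergence, $|\langle1,e_\chi\rangle|^2\,d\sigma$ is concentrated at $1$. Since $\langle1,e_\chi\rangle$ vanishes exactly on $\bigcup_{k\in J}\mathcal Z_k$, the support of $\sigma$ is as stated.

Finally, $\langle w_F,e_\chi\rangle$ vanishes at $\chi=1$ and on $\mathcal Z_j$ for $j\in J\setminus F$. On $\mathcal Z_k$, for $k\in F$, it equals $\langle\Pi_kw_F,e_\chi\rangle$. The lower bound in \eqref{eq:sigma} for $w_F$ and the upper bound for each $\Pi_kw_F$ give \eqref{eq:test}.
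\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $b<2$ is \cite[Theorem~1.2]{WT}, and $\mu_2$ is spectral. Let $b>2$.

Suppose that $b^m$ is an odd integer. Then there is no frame by \cite{FSW}, and Lemma~\ref{lem:obstruction} gives a short proof. Take $J=\{1,m+1\}$. Since $\mathcal Z_{m+1}\subset\mathcal Z_1$, the function $\langle w_{\{m+1\}},e_\chi\rangle$ vanishes on the support of $\sigma$. This contradicts \eqref{eq:sigma}.

Now suppose that no power of $b$ is an odd integer. If $b$ is not an algebraic integer, use Proposition~\ref{prop:free}. If it is an algebraic integer of even norm, use Proposition~\ref{prop:even}. Otherwise its norm is odd and of modulus at least $3$. An integer power of $b$ would then be odd, so there is none, and Proposition~\ref{prop:odd} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:units}]
Part (3) is contained in Proposition~\ref{prop:free}. For (1) and (2), suppose that a frame with bounds $A,B$ exists.

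(1) Let $v=b^m$ be a quadratic unit. After replacing $m$ by $6m$, it has norm $1$ and even trace. Then $v^i+v^{-i}$ is an even integer for all $i$. Choose a set $F\subset m\N$ of $N$ elements, with no three-term arithmetic progression and with $2\min F>\max F$. Let $J=[1,2\max F]$.

Fix $k\in F$. The pairs $\{l,2k-l\}$, for $l\in F\setminus\{k\}$, are disjoint, and each meets $F$ only in $l$. Also $b^{-l}+b^{-(2k-l)}\in2\Z b^{-k}$. So for $\chi\in\mathcal Z_k$, the function $e_\chi$ is unchanged when the digits $00$ on such a pair are replaced by $11$. Let $\Pi_k$ be the projection onto the functions with these $N-1$ invariances. On each pair it halves the squared norm of $(-1)^{\omega_l}$. Hence $\|\Pi_kw_F\|^2=2^{1-N}$, and \eqref{eq:test} gives $A\le BN2^{1-N}$. This is false for large $N$.

(2) Let $\alpha\mapsto\alpha'$ be a non-real embedding of $\Q(b)$, so that $|b'|=b^{-1/2}$. For a large integer $t$ put $K=(t,9t]$ and $J=[1,11t]$. Given $k\in K$, partition the words on $[k-t,k+2t]$ into \emph{lines}, two words being on the same line if $a(\omega-\omega')\in\Z b^{-k}$.

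The map $\alpha\mapsto\alpha-\alpha'$ sends $\Gamma=\Z[b]$ onto a lattice in $\C$ and has kernel $\Z$. For $\alpha=b^ka(\omega)$, both $\alpha$ and $\alpha'$ are $O(b^t)$. So the $2^{3t+1}$ words fall into $O(b^{2t})$ lines.

A line contains at most $2^{L+1}$ words with prescribed digits in $K$. Indeed, $K$ contains $[k-t,k]$ or $[k,k+2t]$. In the first case, two such words have $|b^ka(\omega-\omega')|<1$, so they coincide. In the second case they agree outside $[k-L,k]$, by Lemma~\ref{lem:arith}(2).

Choose a word $\omega$ uniformly at random, and then $\omega'$ uniformly on its line. Let $d$ be the number of positions in $K$ at which they differ, so that $d\le3t+1\le|K|/2$. The two counts above show that the probability of $d<\varepsilon|K|$ is
$$
O\Bigl(b^{2t}\,8^{-t}\sum_{i<8\varepsilon t}\binom{8t}{i}\Bigr).
$$
Since $b^2<8$, we can fix $\varepsilon\in(0,\frac12)$ so that this tends to zero as $t\to\infty$, uniformly in $k$.

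Let $\Pi_k$ be the projection onto the functions satisfying $f(\omega)=(-1)^{b^ka(\omega-\omega')}f(\omega')$ on each line, the digits outside $[k-t,k+2t]$ being held fixed. It fixes $e_\chi$ for $\chi\in\mathcal Z_k$. Extending $\omega$ and $\omega'$ by the same digits outside this interval, we have
$$
\|\Pi_kw_F\|^2=\E\bigl[(-1)^{b^ka(\omega-\omega')}w_F(\omega)w_F(\omega')\bigr].
$$
Now choose $k_1,\dots,k_N$ independently and uniformly in $K$, and put $w=\prod_iw_{\{k_i\}}$. Conditioning on $k_i$ and averaging over the other indices gives
$$
\E\|\Pi_{k_i}w\|^2\le\max_{k\in K}\E\,(1-2d/|K|)^{N-1}\le(1-2\varepsilon)^{N-1}+o(1)
$$
as $t\to\infty$. The $k_i$ are distinct with probability $1-o(1)$, and in that case \eqref{eq:test} applies to $w$. Taking expectations and letting $t\to\infty$, we get $A\le BN(1-2\varepsilon)^{N-1}$. This is again false for large $N$.
\end{proof}

\end{document}
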